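# Cosh gradient systems from reacting random walkers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study random walkers of several species on the discrete torus which react on each site according to the law of mass action. In the hydrodynamic scaling, and without any bound on the occupation numbers, we prove a large-deviation principle for the densities and the reaction fluxes, with matching bounds on all paths. The result covers reversible binding networks such as $A+B\rightleftharpoons C$, of any order, in every dimension, and with arbitrary rate constants. It also covers all detailed-balance networks of order at most $1+2/d$. For detailed-balance networks that conserve the number of particles this exponent is sharp.

Under detailed balance the rate function is the energy-dissipation functional of the gradient system that combines Wasserstein diffusion with cosh-type reaction. We prove the chain rule for this system without any restriction on the order or the dimension.

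**Notation.**

| Symbol | Meaning |
|---|---|
| $\Omega_T$, $p$ | $[0,T]\times\mathbb T^d$, and the critical exponent $1+2/d$ |
| $\lvert c\rvert$, $c^\alpha$, $(k)_\alpha$ | $\sum_i\lvert c_i\rvert$, $\prod_ic_i^{\alpha_i}$, and $\prod_ik_i(k_i-1)\cdots(k_i-\alpha_i+1)$ |
| $h(a\vert b)$, $\mathcal H$ | $a\log(a/b)-a+b$, and its integral summed over the species |
| $\mathsf C^*$, $\mathsf C(J\vert\sigma)$ | $\mathsf C^*(\xi)=4(\cosh\frac\xi2-1)$, and $\sup_\xi[J\xi-\sigma\mathsf C^*(\xi)]$ |
| $\chi$ | a smooth non-increasing cutoff, equal to $1$ on $[0,1]$ and $0$ on $[2,\infty)$ |

## 1 Introduction

A mass-action reaction-diffusion system is an evolution equation of the form
$$\partial_t\rho_i=D_i\Delta\rho_i+\sum_r(\beta_{ri}-\alpha_{ri})\,k_r\rho^{\alpha_r},\qquad i=1,\dots,n.\tag{1.1}$$
Under detailed balance it is a gradient flow of the relative entropy, for many different dissipation potentials. Peletier and Schlichting [PS23] argue that cosh-type potentials are natural because they arise from large deviations and from coarse-graining. For (1.1) they postulate such a structure by adding the potentials for diffusion and for reaction [PS23, Example B+C]. They also warn that composing gradient systems in this way needs microscopic justification.

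The purpose of this paper is to give that justification, starting from individual molecules that diffuse and react on contact. The reactions are then local, nonlinear and unbounded. The rate function is not convex, and paths of finite cost can be unbounded. For $A+B\rightleftharpoons C$ in three dimensions the reaction term is even supercritical for the available a priori bounds.

**Outline.** Section 1 describes the model and the results, and ends with comments on the literature. Section 2 proves the chain rule. Section 3 contains the estimates on the particle system, and Section 4 derives the large-deviation bounds. The lower bound relies on an approximation theorem, which is proved in Section 5.

### 1.1 Reacting random walkers

A *network* is a finite set $\mathsf R$ of reactions $\alpha_r\to\beta_r$, with $\alpha_r\ne\beta_r$ in $\mathbb N_0^n$ and rate constants $k_r>0$. We always assume that each reaction $r$ is accompanied by its reverse $\bar r$. We write $\gamma_r=\beta_r-\alpha_r$ and $\Gamma q=\sum_r\gamma_rq_r$. *Detailed balance* means that $k_r(c^*)^{\alpha_r}=k_{\bar r}(c^*)^{\beta_r}$ for some $c^*\in(0,\infty)^n$ and all $r$.

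A configuration $\eta$ assigns a vector $\eta_x\in\mathbb N_0^n$ to each site $x$ of $(N^{-1}\mathbb Z/\mathbb Z)^d$. Each particle of species $i$ jumps to each neighbouring site at rate $D_iN^2$, where $D_i>0$. Reaction $r$ replaces $\eta_x$ by $\eta_x+\gamma_r$ at rate $k_r(\eta_x)_{\alpha_r}$. Initially the $\eta_{x,i}$ are independent Poisson variables with means $\rho_i^\circ(x)$, where $\rho^\circ$ is continuous and positive.

We observe
$$\rho^N_t=N^{-d}\sum_x\eta_x(t)\,\delta_x,\qquad q^N_r=N^{-d}\sum_{\text{occurrences }(t,x)\text{ of }r}\delta_{(t,x)}.$$
The pair $(\rho^N,q^N)$ lies in $\mathcal X=D([0,T];\mathcal M_{\ge0}(\mathbb T^d)^n)\times\mathcal M_{\ge0}(\Omega_T)^{\mathsf R}$, with the Skorokhod and narrow topologies.

We consider two classes of networks.

* **(B) Binding networks.** The species can be numbered so that every reaction with $|\alpha_r|\ge2$ has either $\beta_r=0$, or $\beta_r=e_s$ with $s$ larger than the index of each reactant. The rate constants are arbitrary.
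* **(S) Networks of small order.** Detailed balance holds, and $|\alpha_r|\le p$ for all $r$.

**Example A (Binding).** In every dimension, (B) contains $A+B\rightleftharpoons C$, electron-hole recombination $A+B\rightleftharpoons\emptyset$, the enzyme mechanism $E+S\rightleftharpoons ES\rightleftharpoons E+P$, and finite reversible coagulation-fragmentation systems. Driven cycles without detailed balance are allowed.

**Example B (Exchange).** Class (S) contains all bimolecular detailed-balance networks for $d=2$, such as $A+B\rightleftharpoons C+D$, and all trimolecular ones for $d=1$.

### 1.2 The large-deviation principle

**Definition 1.1 (Continuity equation).** We write $(\rho,j,s)\in\mathrm{CE}$ if the following hold.

1. The curve $t\mapsto\rho_t\in\mathcal M_{\ge0}(\mathbb T^d)^n$ is narrowly continuous, $\rho_t$ has a density for a.e. $t$, and $\mathcal H(\rho_0|\rho^\circ)<\infty$.
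2. We have $\nabla\rho,j,s\in L^1(\Omega_T)$ and $\partial_t\rho+\operatorname{div}j=s$ in distributions.
3. The *action density* $\mathfrak a(\rho,j)=\sum_i(|\nabla\rho_i|^2+|j_i|^2)/\rho_i$ is integrable, with $0/0=0$.

For $0\le q\in L^1(\Omega_T)^{\mathsf R}$ with $(\rho,j,\Gamma q)\in\mathrm{CE}$, set
$$\mathcal J(\rho,j,q)=\mathcal H(\rho_0|\rho^\circ)+\int_{\Omega_T}\sum_i\frac{|j_i+D_i\nabla\rho_i|^2}{4D_i\rho_i}+\int_{\Omega_T}\sum_rh(q_r|k_r\rho^{\alpha_r}).$$
Set $\mathcal J=\infty$ otherwise, and let $I(\rho,q)=\inf_j\mathcal J(\rho,j,q)$.

**Theorem 1.2 (Large deviations).** *Let $d\ge1$ and $T>0$, and assume (B) or (S). Then $(\rho^N,q^N)$ satisfies the large-deviation principle in $\mathcal X$ with speed $N^d$ and good rate function $I$.*

The zeros of $I$ correspond to the weak solutions of (1.1) with initial datum $\rho^\circ$, finite action and integrable reaction rates. No uniqueness or regularity theory for (1.1) is used in the proof.

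The exponent in (S) cannot be improved.

**Theorem 1.3 (Sharpness).** *Assume detailed balance and $|\alpha_r|=|\beta_r|$ for all $r$. Then $(\rho^N,q^N)$ satisfies a large-deviation principle in $\mathcal X$ with speed $N^d$ and some good rate function if and only if $\max_r|\alpha_r|\le1+2/d$.*

### 1.3 The cosh gradient structure arises by contraction

Assume detailed balance, and let $\mathsf R^+$ contain one reaction from each pair $\{r,\bar r\}$. Put $a_r=k_r\rho^{\alpha_r}$ and $\sigma_r=\sqrt{a_ra_{\bar r}}$. The gradient system in question is
$$\mathcal E(\rho)=\mathcal H(\rho|c^*),\qquad\mathcal R^*(\rho;\Xi,\xi)=\sum_i\frac{D_i}2\int\rho_i|\Xi_i|^2+\sum_{r\in\mathsf R^+}\int\sigma_r\,\mathsf C^*(\xi_r).$$
For net fluxes $J\in L^1(\Omega_T)^{\mathsf R^+}$ with $(\rho,j,\Gamma J)\in\mathrm{CE}$, its dissipation functional is
$$\mathcal D(\rho,j,J)=\int_{\Omega_T}\sum_i\Big[\frac{|j_i|^2}{2D_i\rho_i}+2D_i|\nabla\sqrt{\rho_i}|^2\Big]+\sum_{r\in\mathsf R^+}\Big[\mathsf C(J_r|\sigma_r)+2(\sqrt{a_r}-\sqrt{a_{\bar r}})^2\Big].$$
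We set $\mathcal D=\infty$ otherwise.

**Theorem 1.4 (Chain rule).** *Consider any detailed-balance network in any dimension. If $\mathcal D(\rho,j,J)<\infty$, then for all $t\in[0,T]$*
$$\mathcal E(\rho_t)-\mathcal E(\rho_0)=\int_0^t\!\!\int\Big[\sum_i\frac{j_i\cdot\nabla\rho_i}{\rho_i}-\sum_{r\in\mathsf R^+}J_r\log\frac{a_r}{a_{\bar r}}\Big].$$
*Each term is integrable, and is read as zero where the corresponding flux vanishes. Consequently $\mathcal E(\rho_T)-\mathcal E(\rho_0)+\mathcal D\ge0$, with equality exactly when $j_i=-D_i\nabla\rho_i$ and $J_r=a_r-a_{\bar r}$.*

**Corollary 1.5 (The rate function is the energy-dissipation functional).** *Assume detailed balance and either (B) or (S). Then $\rho^N$ satisfies the large-deviation principle with good rate function*
$$\mathcal H(\rho_0|\rho^\circ)+\tfrac12\Big[\mathcal E(\rho_T)-\mathcal E(\rho_0)+\inf_{j,J}\mathcal D(\rho,j,J)\Big],$$
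*understood as $+\infty$ when the infimum is infinite.*

**Remark 1.6 (Tilting).** For Arrhenius rates $k_r=\exp(\alpha_r\cdot E-E_r^{\rm act})$ with $E^{\rm act}_r=E^{\rm act}_{\bar r}$, the prefactor selected by the particle system is
$$\sigma_r=e^{(\alpha_r+\beta_r)\cdot E/2-E_r^{\rm act}}\sqrt{\rho^{\alpha_r}\rho^{\beta_r}}.$$
It depends on the energies in the same way as the prefactor that [PS23, Section 4] obtains for $A\rightleftharpoons B$ from Kramers' limit.

### 1.4 Partial conclusion

The proof has two main ingredients.

* The upper bound needs uniform integrability of the reaction rates on the exponential scale, although a Poisson variable has no exponential moment of its square. We reduce this to a Schrödinger inequality for one particle in the frozen field of the others. The reduction reaches the critical exponent.
* The lower bound needs smooth approximations of arbitrary paths of finite cost. Mollification is not enough, because a path can keep $\rho_A\rho_B$ integrable by segregating two large densities, and mollification mixes them. We bind the overlap into the product species. This costs a factor $|\log\varepsilon|$, which we recover by a suitable choice of the scale $\varepsilon$.

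Irreversible networks are not treated. For $A+B\rightleftharpoons C+D$ with $d\ge3$, Theorem 1.3 rules out the principle for the fluxes, and we do not settle whether the densities alone satisfy one.

### 1.5 Bibliographic comments

*Large deviations.* For well-mixed networks see [ADE18, PR18], and [MPPR17] for the link with the cosh structure. Extensions to reaction-diffusion systems are developed formally in [Ren18, MSW22]. Hydrodynamic limits of reacting walkers are treated in [DMP91].

The closest rigorous large-deviation results concern one species with at most one particle per site. Jona-Lasinio, Landim and Vares [JLV93] obtain the lower bound on smooth paths, and [BL12, LT18] complete it under concavity assumptions on the rates. For conservative dynamics with unbounded occupation numbers see [KO90, KL99, FG23]. Gess and Heydecker [GH26] solve a related integrability problem for a superlinear zero-range process by a multiscale argument. We know of no earlier full principle in this scaling for unbounded, local, nonlinear mass-action reactions.

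*Chain rule.* Heinze, Mielke and Stephan [HMS25] prove the chain-rule inequality, allowing drift potentials, under the conditions $|\alpha_r|,|\beta_r|\le p$ and $|\alpha_r|+|\beta_r|<2p$, or under $L^\infty$ bounds. These growth conditions exclude $A+B\rightleftharpoons C$ for $d=3$. The truncations that we use to remove them are adapted from Fischer [Fis15, Fis17].

*Tools.* Bounding a many-body operator one particle at a time is familiar from the stability of matter [LS10]. Lemma 3.4 uses Barbour's form of the Stein–Chen method [Bar88]. The summation over scales in Section 5.3 is in the spirit of [Ngu06], and the use of random parameters before a singular projection follows Federer–Fleming and Hardt–Lin [HL87]. The logarithmic cost of sending a flux through a near-vacuum is the mechanism behind the cell formula of [PS23, Section 3.2].

## 2 The chain rule

### 2.1 Renormalization

**Lemma 2.1.** *Let $(\rho,j,s)\in\mathrm{CE}$, and let $f\in C^2([0,\infty)^n)$ have compactly supported derivative. Then*
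$$\partial_tf(\rho)+\operatorname{div}(Df(\rho)j)=D^2f(\rho)[\nabla\rho,j]+Df(\rho)\cdot s.$$
*The identity may be integrated between any two times at which $\rho_t$ has a density.*

*Proof.* The identity holds after mollifying $(\rho,j,s)$ in space. The term with $D^2f$ is bounded by a multiple of the action density of the mollified pair. By Jensen's inequality this is at most the mollification of $\mathfrak a(\rho,j)$, which converges in $L^1$. Generalized dominated convergence gives the claim. ∎

Fix any $c^*\in(0,\infty)^n$. Let $h_\delta(c)=\sum_ih(c_i+\delta|c_i^*)$ and $\ell_i^\delta=\log((\rho_i+\delta)/c_i^*)$. Define $\Theta_M$ by $\Theta_M(0)=0$ and $\Theta_M'(y)=\chi(M^{-1}\log\log(e+y))$. Then
$$|\Theta_M''(y)|\le\frac C{M(e+y)\log(e+y)},\qquad\sum_i\rho_i(\ell_i^\delta)^2\le C(e+h_\delta)\log(e+h_\delta).$$
Lemma 2.1 therefore gives, whenever $\rho_t$ has a density,
$$\Big[\int\Theta_M(h_\delta(\rho))\Big]_0^t=\int_0^t\!\!\int\Theta_M'(h_\delta(\rho))\Big[\sum_i\frac{j_i\cdot\nabla\rho_i}{\rho_i+\delta}+s\cdot\ell^\delta\Big]+O(1/M).\tag{2.1}$$
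The error is uniform in $\delta$ and $t$.

*Proof of Theorem 1.4.* Finiteness of $\mathcal D$ forces $J_r=0$ a.e. on $\{\sigma_r=0\}$. Elsewhere Young's inequality gives
$$|J_r\log(a_r/a_{\bar r})|\le\mathsf C(J_r|\sigma_r)+2(\sqrt{a_r}-\sqrt{a_{\bar r}})^2.\tag{2.2}$$
If $\gamma_{ri}\ne0$, then $\sigma_r\le C_L\sqrt{\rho_i}$ on $\{|\rho|\le L\}$. On that set
$$|J_r\log\rho_i|\le\mathsf C(J_r|\sigma_r)+\sigma_r\mathsf C^*(\log\rho_i)\le\mathsf C(J_r|\sigma_r)+C_L.$$
Since $\Theta_M'$ has compact support, we may let $\delta\to0$ in (2.1). We then let $M\to\infty$, using (2.2) on the right and monotone convergence on the left.

This proves the identity at all times at which $\rho_t$ has a density, and bounds $\mathcal E(\rho_t)$ uniformly at those times. By lower semicontinuity every $\rho_t$ has finite entropy, so the identity holds for all $t$. The last assertion is Young's inequality and its equality case. ∎

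### 2.2 Paths of finite cost

The Gagliardo–Nirenberg inequality
$$\int v^p\le C\Big(\int|\nabla\sqrt v|^2+\int v\Big)\Big(\int v\Big)^{2/d}\tag{2.3}$$
shows that $\rho\in L^p(\Omega_T)$ for every element of CE.

**Lemma 2.2.** *Let $\mathcal J(\rho,j,q)<\infty$.*

1. *The functions $\rho^{\alpha_r}$ and $h(q_r|\rho^{\beta_r})$ are integrable.*
2. *The curves $t\mapsto\rho_t$ and $t\mapsto h_0(\rho_t)$ are continuous in $L^1(\mathbb T^d)$.*
3. *Under (B), $q_r\log_+q_r$ is integrable. So is $q_r\log_+(1/\rho_i)$ for each species $i$ on either side of $r$.*

*Proof.* Integrability of $\rho^{\alpha_r}$ follows from $h(q|a)\ge a/2-q\log2$. Take $c^*=1$ in (2.1) and use
$$q_r\gamma_r\cdot\ell^\delta\le q_r\log_+(q_r/\rho^{\alpha_r})+(\rho+\delta)^{\beta_r}-h\big(q_r|(\rho+\delta)^{\beta_r}\big).$$
The left side of (2.1) is bounded below, and $\rho^{\beta_r}=\rho^{\alpha_{\bar r}}$ is integrable. Fatou's lemma, as $\delta\to0$, $M\to\infty$ and $t\uparrow T$, completes part 1.

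It follows that $q_r\log(\rho^{\beta_r}/\rho^{\alpha_r})$ is integrable. If species $i$ occurs in the side $y\in\{\alpha_r,\beta_r\}$, then
$$q_r\log_+(1/\rho_i)\le q_r\log_+(q_r/\rho^y)+1+|y|\,q_r\log(1+|\rho|).\tag{2.4}$$
Thus $q_r\log\rho_i$ is integrable on $\{|\rho|\le L\}$, and we can pass to the limit in (2.1) as in the previous proof. Hence $t\mapsto\int h_0(\rho_t)$ is continuous. Weak convergence together with convergence of a strictly convex entropy implies strong convergence in $L^1$ [Vis84]. With Scheffé's lemma this gives part 2.

Under (B), one side $y$ of $r$ satisfies $\rho^y\le1+|\rho|$. Apply $q\xi\le h(q|a)+ae^\xi$ with $a=\rho^y$ and $\xi=(p-1)\log(1+|\rho|)$. Since $\rho\in L^p$, we find $q_r\log(1+|\rho|)\in L^1$. Part 3 follows from this and (2.4). ∎

## 3 Superexponential estimates

In this section the network satisfies (B) or detailed balance. Let $\nu$ be the product Poisson measure with mean $c^*$ under detailed balance, and with mean $1$ otherwise. Then $\|d\,\mathrm{law}(\eta(0))/d\nu\|_{L^2(\nu)}\le e^{CN^d}$.

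The process does not explode. Under (B) the number of particles grows at most at a linear rate. Under detailed balance $\nu$ is reversible and gives a finite mean to the total jump rate.

For lattice functions we write $\int u=N^{-d}\sum_xu(x)$, and $\nabla_N$ denotes the difference quotient. Events $E_N^a$ are *negligible* in a given limit of the parameter $a$ if $\limsup_NN^{-d}\log\mathbb P(E_N^a)\to-\infty$.

The *spectators* of a reaction are the $|\eta_x-\alpha_r|$ particles at its site that do not take part in it. Let $Z_m$ be $N^{-d}$ times the number of reactions with more than $m$ spectators, and put
$$X_m=\int_0^T\!\!\int|\eta|^p\mathbf 1_{|\eta|>m},\qquad\mathsf H=\sup_{t\le T}\int|\eta|\log(e+|\eta|).$$

### 3.1 Reduction to one particle

Call a potential $W(t,x;\eta)$, continuous in $t$, *admissible* for species $i$ if
$$\int W(t,\cdot\,;\eta)\psi^2\le D_i\int|\nabla_N\psi|^2\qquad\text{for all }t,\eta,\psi.$$
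Write $\mathcal W(t,\eta)=\int\eta_{x,i}W(t,x;\eta-e_{x,i})$, where $e_{x,i}$ is one particle of species $i$ at $x$.

**Lemma 3.1.** *There is $C_0$ such that, with $Y_t=C_0\int_0^t\int(1+|\eta|)$, every admissible $W$ and every $F\ge0$ satisfy*
$$\mathbb E\big[e^{N^d(\int_0^t\mathcal W-Y_t)}F(\eta(t))\big]\le e^{C_0N^d}\|F\|_{L^2(\nu)}.\tag{3.1}$$
*Under detailed balance $Y$ may be omitted. Under (B) or (S), for each $\lambda>0$ there is $C_\lambda$ such that for all $m$*
$$\mathbb E\,e^{N^d(\lambda Z_m-C_\lambda X_m-Y_T)}\le e^{C_0N^d}.\tag{3.2}$$

*Proof.* Kill the process when it leaves a finite set of configurations. It suffices to show that the Feynman–Kac generator has non-positive quadratic form in $L^2(\nu)$ on finitely supported functions $g$. The evolution is then a contraction, and Cauchy–Schwarz and monotone convergence give the estimates.

We use the Poisson identity
$$\int(\eta_x)_\alpha G(\eta)\,d\nu=(c^*)^\alpha\int G(\zeta+\alpha\delta_x)\,d\nu(\zeta).$$
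With $\psi_\zeta(x)=g(\zeta+e_{x,i})$, the potential and the jumps of species $i$ contribute
$$c_i^*N^d\int d\nu(\zeta)\int\big[W(t,\cdot\,;\zeta)\psi_\zeta^2-D_i|\nabla_N\psi_\zeta|^2\big]\le0.$$
The jumps of the other species also contribute non-positive terms.

Put $\kappa_r=k_r(c^*)^{\alpha_r}$ and $g_y=g(\zeta+y\delta_x)$. The pair $r,\bar r$ at the site $x$ contributes
$$\int\big[(\kappa_r+\kappa_{\bar r})\,w\,g_{\alpha_r}g_{\beta_r}-\kappa_rg_{\alpha_r}^2-\kappa_{\bar r}g_{\beta_r}^2\big]d\nu(\zeta),$$
where $w=1$ for (3.1) and $w=\exp(\lambda\mathbf 1_{|\zeta_x|>m})$ for (3.2). The bracket is at most $Cw^2g_y^2$, where $y$ is a side of smallest order. Under detailed balance it is non-positive where $w=1$.

Now apply the Poisson identity backwards. Under (B), the part with $w=1$ is at most $C\int(1+|\eta_x|)g^2d\nu$. The part with $|\zeta_x|>m$ is at most $C_\lambda\int|\eta_x|^p\mathbf 1_{|\eta_x|>m}g^2d\nu$. These terms are cancelled by $Y$ and $C_\lambda X_m$. ∎

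**Lemma 3.2 (Entropy).** *The event $\{\mathsf H>A\}$ is negligible as $A\to\infty$.*

*Proof.* Under (B), the quantity $n_t=N^d+\sum_x|\eta_x(t)|$ increases by bounded amounts at total rate at most $Cn_t$. Hence $\exp(e^{-C't}n_t)$ is a supermartingale for large $C'$, and $\{Y_T>A'\}$ is negligible as $A'\to\infty$. In either case we may therefore restrict to $\{Y_T\le A'\}$.

Let $S_A=\{\eta:\int|\eta|\log(e+|\eta|)>A\}$. Since $\exp(\frac12k\log(e+k))$ is integrable for a Poisson law, $\nu(S_A)\le e^{(C-A/2)N^d}$. For large $N$, the process first enters $S_A$ either at time zero or by a jump from $S_{A-1}$.

The total jump rate $R$ satisfies $\|R\|_{L^4(\nu)}\le CN^{d+2}$. Apply (3.1) with $W=0$ and $F=R\mathbf 1_{S_{A-1}}$, and integrate in time. Together with the initial term this gives the bound $CN^{d+2}e^{(C(A')-A/8)N^d}$. ∎

### 3.2 Uniform integrability at the critical exponent

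**Lemma 3.3.** *For each $\delta>0$, the event $\{X_m>\delta\}$ is negligible as $m\to\infty$. Under (B) or (S), so is $\{Z_m>\delta\}$.*

*Proof.* Partition the lattice into boxes $B$ with sides between $\ell$ and $2\ell$. On each box, with $\psi_B$ the mean of $\psi$,
$$\|\psi-\psi_B\|_{2p}^{2p}\le C\|\nabla_N\psi\|_2^2\,\|\psi\|_2^{4/d}.$$
This follows from the continuum inequality by multilinear interpolation. Hölder's and Young's inequalities then give, for $V\ge0$,
$$\int_BV\psi^2\le D_i\int_B|\nabla_N\psi|^2+e_B\int_B\psi^2,\qquad e_B=C\int_BV^{1+d/2}+2\ell^{-d}\int_BV.$$
Here only edges inside $B$ are used.

Write $u=\eta_{\cdot,i}$ and choose $V=\lambda(u-m)_+^{p-1}$. The potential equal to $V-e_B$ on $B$ is admissible, and $e_B$ does not increase when a particle is removed. Put $y=u(u-1-m)_+^{p-1}$. Outside $S_A$,
$$\mathcal W\ge\lambda\int y-C\lambda^{1+d/2}\Big(\max_B\int_Bu\Big)\int(u-m)_+^p-2\lambda\ell^{-d}A\int(u-m)_+^{p-1}.$$
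For $u\ge m+2$ we have $(u-m)^p\le4y$ and $(u-m)^{p-1}\le4y/m$. The set $\{u=m+1\}$ has measure at most $A/m$. Moreover $\max_B\int_Bu\to0$ as $\ell\to0$, uniformly outside $S_A$.

Choosing first $\ell$ small and then $m$ large, we obtain $\mathcal W\ge\frac\lambda2\int y-1$ outside $S_A$. By (3.1),
$$\mathbb P\Big(\int_0^T\!\!\int y>\delta,\ \mathsf H\le A\Big)\le e^{N^d(C(A)-\lambda\delta/2)}.$$
Since $\lambda$ is arbitrary and $u^p\le4y$ for $u>2m+2$, the first assertion follows by summing over the species. For the second, apply (3.2) on $\{C_\lambda X_m\le1,\ \mathsf H\le A\}$. ∎

### 3.3 Local equilibrium and tightness

For bounded $G:\mathbb N_0^n\to\mathbb R$, let $\widetilde G(c)$ be its expectation under the product Poisson law with mean $c$. Fix a continuous even probability kernel supported in the unit ball. Let $\kappa$ be its rescaling to radius $\varepsilon$, normalized to have sum one on the lattice, and set $\eta^\varepsilon=\kappa*\eta$.

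**Lemma 3.4.** *For $\varphi\in C(\Omega_T)$ and $\delta>0$, the event $\{|\int_0^T\!\int\varphi\,(G(\eta)-\widetilde G(\eta^\varepsilon))|>\delta\}$ is negligible as $\varepsilon\to0$.*

*Proof.* Let $P^c_s$ be the semigroup of the process with immigration rates $c_i$ and unit death rate per particle. The functions
$$F_i(k,c)=\int_0^\infty e^{-s}P_s^c\big[G(\cdot+e_i)-G\big](k)\,ds$$
are bounded and uniformly Lipschitz in $c$. Integrating $\partial_sP_s^cG$ gives Stein's identity
$$G(k)-\widetilde G(c)=\sum_i\big[k_iF_i(k-e_i,c)-c_iF_i(k,c)\big].$$

Put $U(t,x;\eta)=\varphi(t,x)F_i(\eta_x,\eta_x^\varepsilon)$. Since
$$\int|\psi^2-\kappa*\psi^2|\le C\varepsilon\|\psi\|_2\|\nabla_N\psi\|_2,$$
the potentials $\pm\lambda(U-\kappa*U)-C\lambda^2\varepsilon^2$ are admissible.

Each weight of $\kappa$ is $O((\varepsilon N)^{-d})$. This controls both the change of $\eta^\varepsilon$ when a particle is removed and the diagonal term of the convolution. Outside $S_A$ we therefore have, as $N\to\infty$,
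$$\mathcal W=\pm\lambda\int\varphi\big[\eta_iF_i(\eta-e_i,\eta^\varepsilon)-\eta_i^\varepsilon F_i(\eta,\eta^\varepsilon)\big]+O(\lambda^2\varepsilon^2A)+o(1).$$
Apply (3.1) with $\lambda=1/\varepsilon$, and sum over $i$. ∎

**Lemma 3.5.** *Under (B) or (S), the pair $(\rho^N,q^N)$ is exponentially tight in $\mathcal X$.*

*Proof.* Reactions with at most $m$ spectators are dominated by a Poisson process of rate $C_mN^d$. By Lemma 3.3, the event $\{|q^N|(\Omega_T)>A\}$ is therefore negligible as $A\to\infty$. Likewise $\{\sup_t|q^N|([t,t+\tau]\times\mathbb T^d)>\delta\}$ is negligible as $\tau\to0$.

For smooth $\varphi$, let $M_t$ be the change of $\langle\rho^N_{i,t},\varphi\rangle$ caused by the walks. For large $N$,
$$\exp\Big(N^d\Big[\lambda M_t-C_\varphi(|\lambda|+\lambda^2)\int_0^t\!\!\int|\eta|\Big]\Big)$$
is a supermartingale. Doob's inequality on intervals of length $\tau$, together with Lemma 3.2, controls the modulus of continuity of $M$ in the same sense. The mass bound and these moduli give exponential tightness [FK06, Chapter 4]. ∎

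## 4 The large-deviation bounds

Define the truncated rates $G_{r,m}(k)=k_r(k)_{\alpha_r}\mathbf 1_{|k-\alpha_r|\le m}$. Their Poisson averages
$$\widetilde G_{r,m}(c)=k_rc^{\alpha_r}\operatorname{Prob}\big(\mathrm{Poisson}(|c|)\le m\big)$$
are bounded and Lipschitz, and increase to $k_rc^{\alpha_r}$.

### 4.1 Upper bound

**Proposition 4.1.** *Assume (B) or (S), and let $(\rho,q)\in\mathcal X$. Then, with the infimum over neighbourhoods $U$ of $(\rho,q)$,*
$$K:=-\inf_U\limsup_NN^{-d}\log\mathbb P((\rho^N,q^N)\in U)\ \ge\ I(\rho,q).$$

*Proof.* Suppose $K<\infty$. Along a subsequence, condition on shrinking neighbourhoods of probability at least $e^{-N^d(K+o(1))}$. Under the conditioned laws $(\rho^N,q^N)\to(\rho,q)$, and negligible events can be discarded. Moreover, $\mathbb Ee^{N^dX}\le e^{CN^d}$ implies $X\le K+C+o(1)$ in conditioned probability. The jumps of $\rho^N$ have size $O(N^{-d})$, so $\rho$ is continuous.

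**Step 1. Fisher information.** For a smooth vector field $H$, summation by parts shows that $-\operatorname{div}H-|H|^2/D_i-1$ is admissible for large $N$. By (3.1),
$$\sup_H\int_{\Omega_T}\big(-\operatorname{div}H-|H|^2/D_i\big)\,d\rho_i<\infty.$$
Riesz' theorem gives $\nabla\rho_i=g_i\rho_i$ with $g_i\in L^2(\rho_i)$. For a.e. $t$ the gradient of $\rho_{i,t}$ is thus a finite measure, so $\rho_{i,t}$ has a density. Furthermore $|\nabla\rho_i|^2/\rho_i\in L^1$.

**Step 2. Exponential martingales.** For smooth $\varphi$ let
$$L_i(\varphi)=\big[\langle\rho_{i,t},\varphi_t\rangle\big]_0^T-\int_{\Omega_T}\rho_i(\partial_t+D_i\Delta)\varphi-\langle(\Gamma q)_i,\varphi\rangle.$$
Fix smooth $f_i,\varphi_i,\xi_r$. Consider the exponential supermartingale that weights each initial particle by $e^{f_i}$, each jump $x\to y$ by $e^{\varphi_i(t,y)-\varphi_i(t,x)}$, and each reaction with at most $m$ spectators by $e^{\xi_r}$. Lemmas 3.3 and 3.4 yield
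$$\begin{aligned}&\sum_i\Big[\langle\rho_{i,0},f_i\rangle-\int\rho_i^\circ(e^{f_i}-1)+L_i(\varphi_i)-D_i\int_{\Omega_T}\rho_i|\nabla\varphi_i|^2\Big]\\&\qquad+\sum_r\Big[\langle q_r,\xi_r\rangle-\int_{\Omega_T}(e^{\xi_r}-1)\widetilde G_{r,m}(\rho)\Big]\le K+o(1)\quad\text{as }m\to\infty.\end{aligned}$$
The choice $\xi_r=-1$ shows that $\rho^{\alpha_r}\in L^1$, so we may let $m\to\infty$ for every $\xi$.

The suprema over $f$ and $\xi$ are the two relative entropies in $\mathcal J$. In particular $q$ has a density. By Riesz' theorem the supremum over $\varphi_i$ equals $\int\rho_i|b_i|^2/4D_i$ for some $b_i$ with $L_i(\varphi)=\int\rho_ib_i\cdot\nabla\varphi$. Taking $j_i=\rho_ib_i-D_i\nabla\rho_i$ gives $\mathcal J(\rho,j,q)\le K$. ∎

### 4.2 Lower bound

A path $(\rho,j,q)$ is *regular* if it is smooth on $\Omega_T$, has $\rho,q>0$, and satisfies $\partial_t\rho+\operatorname{div}j=\Gamma q$.

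**Proposition 4.2.** *Assume (B) or detailed balance. If $(\rho,j,q)$ is regular and $U$ is a neighbourhood of $(\rho,q)$, then*
$$\liminf_NN^{-d}\log\mathbb P((\rho^N,q^N)\in U)\ge-\mathcal J(\rho,j,q).$$

*Proof.* Put $b_i=(j_i+D_i\nabla\rho_i)/\rho_i$ and $\theta_r=q_r/\widetilde G_{r,m}(\rho)$. Let $\mathbb Q_N$ be the law of the process with Poisson initial profile $\rho_0$, jump rates $D_iN^2\exp(b_i(t,x)\cdot(y-x)/2D_i)$, and reaction rates $\theta_r(t,x)G_{r,m}(\eta_x)$.

These reaction rates are bounded. Hence $\eta$ is dominated by independent walkers that are never removed and are added in bounded batches at a constant rate per site. The column sums of the generator of one walker are $O(1)$, so its transition kernel has bounded column sums. The dominating occupation numbers are therefore compound Poisson, with bounded jumps and bounded means. Thus all moments of $\eta_x(t)$ are bounded uniformly in $N,t,x$.

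Girsanov's formula now bounds the relative entropy $\operatorname{Ent}(\mathbb Q_N|\mathbb P)$ by $CN^d$. By the entropy inequality, the replacement in Lemma 3.4 holds in $\mathbb Q_N$-probability.

The martingale parts of $\langle\rho^N_t,\varphi\rangle$ and $\langle q^N,\xi\rangle$ have variance $O(N^{-d})$. So the laws are tight, and every limit point $(\rho',q')$ has $\rho'\in L^2(\Omega_T)$ and satisfies
$$\partial_t\rho_i'+\operatorname{div}(\rho_i'b_i)-D_i\Delta\rho_i'=(\Gamma q')_i,\qquad q_r'=\theta_r\widetilde G_{r,m}(\rho'),\qquad\rho_0'=\rho_0.$$
The nonlinearity is globally Lipschitz. Duhamel's formula in $L^1$ gives $(\rho',q')=(\rho,q)$.

The moment bounds extend the replacement to polynomials and to expectations. Therefore $N^{-d}\operatorname{Ent}(\mathbb Q_N|\mathbb P)$ converges to
$$\mathcal H(\rho_0|\rho^\circ)+\int_{\Omega_T}\sum_i\frac{\rho_i|b_i|^2}{4D_i}+\int_{\Omega_T}\sum_r\big[q_r\log\theta_r-q_r+k_r\rho^{\alpha_r}\big].$$
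Since $\mathbb Q_N((\rho^N,q^N)\in U)\to1$, the entropy inequality gives the lower bound with this constant. Finally let $m\to\infty$. ∎

The remaining ingredient is proved in Section 5.

**Theorem 4.3 (Approximation).** *Assume (B) or (S), and let $\mathcal J(\rho,j,q)<\infty$. There are regular paths $(\rho^k,j^k,q^k)$ with $\rho^k\to\rho$ in $C([0,T];L^1)$, $q^k\to q$ in $L^1$, and $\limsup_k\mathcal J(\rho^k,j^k,q^k)\le\mathcal J(\rho,j,q)$.*

### 4.3 Proofs of the main results

*Proof of Theorem 1.2.* By Propositions 4.1 and 4.2 and Theorem 4.3, the local upper and lower rates both equal $I$ at every point. This gives a weak large-deviation principle and the lower semicontinuity of $I$ [DZ98, Theorem 4.1.11]. Lemma 3.5 upgrades it to a full principle with good rate function [DZ98, Lemma 1.2.18]. ∎

*Proof of Theorem 1.3.* Sufficiency is Theorem 1.2. For necessity, suppose that reaction $r_0$ has order $k>p$. Let $v(t)$ be the heat kernel at time $t+\varepsilon$, divided by $|\log\varepsilon|$. Set
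$$\rho=(1+v)c^*,\qquad j=-\nabla\rho,\qquad q_r=k_r\rho^{\alpha_r}=q_{\bar r}.$$
These paths are regular. Their initial entropy is bounded as $\varepsilon\to0$, hence so is $\int_{\Omega_T}|\nabla v|^2/(1+v)$, and hence so is $\mathcal J$. On the other hand,
$$\int_{\Omega_T}q_{r_0}\ge c\,|\log\varepsilon|^{-k}\varepsilon^{1-d(k-1)/2}\longrightarrow\infty.$$
By Proposition 4.2, any rate function is at most $\mathcal J$ on these paths. Its sublevel sets therefore cannot all be compact. ∎

*Proof of Corollary 1.5.* We apply the contraction principle. Where $\sigma_r>0$, Legendre duality gives
$$\min_{q_r-q_{\bar r}=J_r}\big[h(q_r|a_r)+h(q_{\bar r}|a_{\bar r})\big]=\tfrac12\mathsf C(J_r|\sigma_r)+(\sqrt{a_r}-\sqrt{a_{\bar r}})^2-\tfrac12J_r\log\frac{a_r}{a_{\bar r}}.$$
The minimum is attained when $q_rq_{\bar r}=\sigma_r^2$.

Suppose $\mathcal J<\infty$. By Lemma 2.2 both fluxes vanish where $\sigma_r=0$, so the cost there is $(\sqrt{a_r}-\sqrt{a_{\bar r}})^2$. The logarithmic term is integrable by the same lemma. Hence $\mathcal D<\infty$. Expanding the square in $\mathcal J$ and applying Theorem 1.4 gives one inequality.

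Conversely, suppose $\mathcal D<\infty$. One of $a_r,a_{\bar r}$ is integrable by (2.3), and then so is the other. The minimizing fluxes are at most $|J_r|+\sigma_r$, hence integrable, and they give equality. ∎

## 5 Approximation by regular paths

### 5.1 Setting

Extend the path $2T$-periodically by
$$\rho(-t)=\rho(t),\qquad j(-t)=-j(t),\qquad q_r(-t)=q_{\bar r}(t).$$
The continuity equation is preserved. By Lemma 2.2, so are the integrability of the reaction cost and the conclusions of that lemma. Norms of periodic functions refer to one period.

It suffices to approximate by *tame* paths $(c,F,w)$, meaning that $(c,F,\Gamma w)\in\mathrm{CE}$, the density $c$ is continuous and positive, and $w\ge0$ is bounded. Indeed, a tame path can be reflected and mollified, after which the same small constant is added to every $w_r$. The cost converges by convexity and dominated convergence.

An overline denotes convolution with $\varepsilon^{-d-2}K(t/\varepsilon^2,x/\varepsilon)$, where $K$ is the probability density proportional to
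$$\exp\big(-3\sqrt{1+t^2}-2\sqrt{1+|x|^2}\big).$$
For $f\in L^1$,
$$|\partial_t^k\nabla^l\bar f|\le C_{k,l}\,\varepsilon^{-2k-l}\,\overline{|f|},\qquad\|\bar f\|_\infty\le C\varepsilon^{-d-2}\|f\|_1.\tag{5.1}$$
We write $\Phi_i(c,F)=|F_i+D_i\nabla c_i|^2/4D_ic_i$. This is convex and one-homogeneous in $(c_i,\nabla c_i,F_i)$, hence subadditive.

### 5.2 Proof of Theorem 4.3 under (S)

**Step 1. Truncation.** Let $\phi(c)=\chi(|c|/L)^2c$, and put
$$\hat\rho=\phi(\rho),\qquad\hat\jmath=D\phi(\rho)j,\qquad\hat q=q\mathbf 1_{|\rho|\le L}.$$
Then $\mathfrak a(\hat\rho,\hat\jmath)\le C\mathfrak a(\rho,j)$. By Lemma 2.1,
$$\partial_t\hat\rho+\operatorname{div}\hat\jmath=\Gamma\hat q+e,\qquad|e|\le C(\mathfrak a(\rho,j)+|q|)\mathbf 1_{L<|\rho|<2L}.$$
The norms $\delta_L=\|e\|_1$ are summable over dyadic $L$. We may therefore take $L\to\infty$ along a sequence with $\delta_L\log L\to0$. Set $\varepsilon=L^{-12}$.

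**Step 2. Removing the error.** Solve, componentwise,
$$(\partial_t-\Delta)v^+=\overline{e_-},\quad v^+(0)=0,\qquad(\partial_t+\Delta)v^-=-\overline{e_+},\quad v^-(T)=0.$$
Then
$$c=\overline{\hat\rho}+v^++v^-+1/L,\qquad F=\overline{\hat\jmath}-\nabla v^++\nabla v^-,\qquad w=\overline{\hat q}$$
is a tame path.

Each component $v$ of $v^\pm$ has mass at most $\delta_L$ and satisfies $0\le v\le L^C$. Testing its equation with $\log(1+Lv)$ gives
$$\int_{\Omega_T}\frac{|\nabla v|^2}{v+1/L}\le C\delta_L\log L\to0.$$
Also $\sup_t\int v\log(1+v)\to0$, and $v\to0$ in $L^p$ by (2.3).

Using Lemma 2.2, we find that $c\to\rho$ in $L^p(\Omega_T)\cap C([0,T];L^1)$ and that the initial entropy converges. Subadditivity and Jensen's inequality give $\limsup\int\Phi_i(c,F)\le\int\Phi_i(\rho,j)$.

**Step 3. The reaction cost.** Fix a reaction and omit its index. Note that $|\alpha|\le3$. With $a=\overline{\hat\rho^\alpha}$,
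$$h(w|kc^\alpha)=h(w|ka)+w\log(a/c^\alpha)+k(c^\alpha-a).$$
The first term is at most $\overline{h(\hat q|k\hat\rho^\alpha)}$, which converges in $L^1$ to $h(q|k\rho^\alpha)$. The last term tends to zero in $L^1$.

The gradient, flux and source of $\hat\rho$ are bounded in $L^1$. Hence
$$\|\hat\rho(\cdot+(\tau,y))-\hat\rho\|_1\le C(|y|+|\tau|^{1/2}),$$
and so $\|a-(\overline{\hat\rho})^\alpha\|_1\le CL^3\varepsilon$. Since $c^\alpha\ge L^{-3}$, we have $a/c^\alpha\le1+1/L$ outside a set $E$ of measure at most $CL^{-5}$. On $E$,
$$w\log_+(a/c^\alpha)\le Cw\log L\le Ch(w|ka)+CL^4.$$
The integral of the right side over $E$ tends to zero. This proves the theorem under (S). ∎

### 5.3 Proof of Theorem 4.3 under (B)

We call the reactions with $|\alpha_r|\ge2$ *associations*. Put $\rho^\varepsilon=\bar\rho+\varepsilon^3$, with $\varepsilon$ dyadic. Step 1 measures the overlap that mollification creates, and Step 2 defines a map that removes it. Steps 3 and 4 control the diffusive cost of applying this map, and Step 5 controls the reaction cost.

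**Step 1. The size of the overlap.** Let
$$f=\sum_i(|\nabla\rho_i|+|j_i|)\,\mathbf 1\{|\nabla\rho_i|+|j_i|>\rho_i/\varepsilon\}.$$
Then $|\nabla\rho_i|+|j_i|\le\rho_i/\varepsilon+f$. The sum of $f/\varepsilon$ over dyadic $\varepsilon$ is at most $4\mathfrak a(\rho,j)$. From now on we let $\varepsilon\to0$ along a sequence with
$$\|f\|_1=o(\varepsilon/|\log\varepsilon|).$$

Gronwall's inequality along lines gives, almost everywhere,
$$\rho_i(t,x+y)\le e^{|y|/\varepsilon}\Big(\rho_i(t,x)+|y|\int_0^1f(t,x+sy)\,ds\Big).$$
Let $K_\varepsilon^x$ be the spatial factor of the kernel and $v=K_\varepsilon^x*\rho_i$. The continuity equation gives
$$|\partial_tv|\le2\varepsilon^{-2}v+CK_\varepsilon^x*(f/\varepsilon+|q|),$$
and Gronwall's inequality applies in time as well. The tails of $K$ decay faster than the two exponential factors grow. Integrating against $K$, we obtain
$$\rho_i^\varepsilon\le C\rho_i+g,\qquad g=\mu_\varepsilon*(\varepsilon f+\varepsilon^2|q|)+\varepsilon^3,\tag{5.2}$$
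for non-negative measures $\mu_\varepsilon$ of uniformly bounded mass.

Let $k_*=\max_r|\alpha_r|$ and $O=\{|\rho^\varepsilon|>\varepsilon^{-1/k_*}\}$, and define
$$m_0=\overline{g\mathbf 1_O+\varepsilon f}+\varepsilon^3.$$
Since $q\in L\log L$, we have
$$\sup_{|E|\le C\varepsilon^\kappa}\int_E|q|=o(1/|\log\varepsilon|)\qquad\text{for each }\kappa>0.\tag{5.3}$$
The set $O$ has measure at most $C\varepsilon^{1/k_*}$. Applying (5.3) to its translates yields the basic estimate
$$\varepsilon^{-2}\,|\log\varepsilon|\,\|m_0\|_1\longrightarrow0.\tag{5.4}$$

We claim that for a large constant $C_1$ the functions
$$(\rho^\varepsilon)^{\alpha_r}\,\mathbf 1\{\rho_i^\varepsilon\ge C_1m_0\text{ for all reactants }i\text{ of }r\}\tag{5.5}$$
are uniformly integrable. By (5.2), the inequality
$$(\rho^\varepsilon)^{\alpha_r}\le C(\rho^{\alpha_r}+g/\varepsilon)$$
holds outside $O$. It also holds wherever $g\le\rho_i^\varepsilon/2$ for all reactants.

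Take a point at which the indicator in (5.5) is one, and the parabolic box of radius $\varepsilon$ around it. On this box each $\rho_i^\varepsilon$ varies by a bounded factor, and the mean of $g\mathbf 1_O$ is at most $Cm_0$. By Markov's inequality, for large $C_1$ the last displayed inequality holds on half of the box. Thus (5.5) is at most $C\,\overline{\rho^{\alpha_r}+g/\varepsilon}$. This converges in $L^1$ because $\|g\|_1\le C\varepsilon^2$, which proves the claim.

**Step 2. Binding the overlap.** Number the associations $r=1,2,\dots$ by increasing index of the product, with those having $\beta_r=0$ last. For $z=(z_0,z')\in[0,\infty)^{1+n}$ set $c^0=z'$, and recursively
$$\mu_r=\min_{i:\alpha_{ri}>0}\frac{c_i^{r-1}}{\alpha_{ri}},\qquad\xi_r=\min\{\mu_r,(2^{r+1}z_0-\mu_r)_+\},\qquad c^r=c^{r-1}+\xi_r\gamma_r.$$
Call the final vector $\Pi(z)=z'+\Gamma\xi(z)$. The maps $\xi$ and $\Pi$ are continuous, with finitely many linear pieces, and have the following properties.

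* **(Π1)** $\Pi(z)\ge0$, $|\Pi(z)|\le|z'|$, and $|\Pi(z)-z'|\le Cz_0$.
* **(Π2)** For each association $r$, either $\Pi(z)^{\alpha_r}=0$, or $z_i\ge z_0$ for all its reactants.
* **(Π3)** For some $C_2$, the map $\xi$ depends on $z_i$, $i\ge1$, only through $\min\{z_i,C_2z_0\}$.

Property (Π1) holds because $\xi_r\le\min\{\mu_r,2^rz_0\}$ and associations reduce the number of particles.

For (Π2), if $\mu_r\le2^rz_0$ then step $r$ exhausts a reactant, and by our ordering no later step produces it. Otherwise every reactant has $c_i^{r-1}>2^rz_0$, and earlier steps contributed at most $(2^r-2)z_0$ to this.

Property (Π3) follows by induction, since $\xi_r$ depends only on $z_0$ and $\min\{\mu_r,2^{r+1}z_0\}$.

Let $\mathscr L$ be the finite set of non-zero linear forms that are pieces of components of $\Pi$ or $\xi$, or differences of two such pieces. Choose $\Lambda\ge e$ so large that, for some $c_0>0$ and all $\ell\in\mathscr L$,
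$$|\ell(z)|\ge c_0\max_{i\in\operatorname{supp}\ell}z_i\tag{5.6}$$
whenever, for some $m>0$, each $z_i/m$ with $i\in\operatorname{supp}\ell$ is within a factor $2$ of the grid $\Lambda^{i+(n+1)\mathbb Z}$. This is possible because different coordinates then have well-separated magnitudes.

**Step 3. Lamination.** Applying $\Pi$ directly could empty a species on a large set through which it carries a flux. We first add a mean-zero oscillation that keeps the small densities near the grids, except on steep transitions.

For $i\ge1$ let $g_k=\Lambda^{i+(n+1)k}$. Let $S_i$ be the continuous staircase that rises linearly from $g_{k-1}$ to $g_k$ on the *ramp*
$$[\log g_k-\min\{1,g_k\},\ \log g_k]$$
and is constant between ramps. Then $S_i(u)\asymp e^u$, and $S_i'(u)\asymp1+e^u$ on ramps.

With $b=3(n+1)\log\Lambda$ and $\vartheta(y)=b\operatorname{dist}(y,2\mathbb Z)$, put
$$M_i(u)=\int_0^1S_i(u+\vartheta(y))\,dy,\qquad\Psi_i(u,y)=\int_0^y\big[S_i(u+\vartheta(y'))-M_i(u)\big]dy'.$$
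We have $M_i\asymp M_i'\asymp e^u$. The function $\Psi_i$ is odd and $2$-periodic in $y$. For $y\in[0,1]$ it equals $b^{-1}\int_u^{u+by}S_i-yM_i(u)$. Hence $\Psi_i$ and its first derivatives are $O(e^u)$, and
$$|M_i''|\le C\big(S_i'(u)+S_i'(u+b)\big),\qquad|D^2\Psi_i|\le C\big(e^u+S_i'(u)+S_i'(u+b)+S_i'(u+\vartheta(y))\big).\tag{5.7}$$

Take independent uniform random variables $\lambda\in[1,2]$ and $\omega_1,\dots,\omega_n\in[0,2]$, with probability $\mathbf P$ and expectation $\mathbf E$. For constants $C_3,C_4,k_0$ chosen below, define
$$m=\lambda C_3m_0,\qquad u_i=M_i^{-1}(\rho_i^\varepsilon/m),\qquad\chi_i=\chi\big(\rho_i^\varepsilon/(C_4m)\big),\qquad\varepsilon'=2^{-k_0}\varepsilon,$$
$$U_i=\varepsilon'\chi_i\,m\,\Psi_i(u_i,x_1/\varepsilon'+\omega_i),\qquad z_i=\rho_i^\varepsilon+\partial_1U_i,\qquad G_i=\bar\jmath_i-(\partial_tU_i)e_1.$$
Set also $z_0=m$ and $G_0=0$. These functions are Lipschitz and periodic, and
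$$\partial_tz+\operatorname{div}G=s:=(\partial_tm,\Gamma\bar q).$$

By (5.1) we have $\varepsilon|\nabla u_i|+\varepsilon^2|\partial_tu_i|\le C$ and $\varepsilon^2|\nabla^2u_i|\le C(1+e^{-u_i}|M_i''(u_i)|)$. Writing $\vartheta_i=\vartheta(x_1/\varepsilon'+\omega_i)$, we find
$$z_i=\chi_i\,m\,S_i(u_i+\vartheta_i)+(1-\chi_i)\rho_i^\varepsilon+O(2^{-k_0})\rho_i^\varepsilon.$$
Call species $i$ *small* at a point if $\rho_i^\varepsilon\le C_4m$ there, and regard the index $0$ as always small. For small $i\ge1$,
$$\partial_{\omega_i}z_i=\pm b\,m\,S_i'(u_i+\vartheta_i)+O(2^{-k_0})\,m\big(e^{u_i}+S_i'(u_i+\vartheta_i)\big).$$
The implied constants do not depend on $C_3$ and $C_4$. We fix $k_0$ so large that $z_i\asymp\rho_i^\varepsilon$ everywhere, and so that for small $i\ge1$:

* off the ramps, $z_i/m$ is within a factor $3/2$ of its grid;
* on a ramp, $|\partial_{\omega_i}z_i|\ge cm$, with the sign of $\vartheta'$.

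Here "on a ramp" refers to the position of $u_i+\vartheta_i$.

Next choose $C_3\ge1$ so that $z_i\ge m$ implies $\rho_i^\varepsilon\ge C_1m_0$. Finally choose $C_4$ so large that the following holds for every species $i$ that is not small. On $z+[0,m]^{n+1}$, the map $\xi$ does not depend on coordinate $i$, and $\Pi_i\ge z_i/2$. This is possible by (Π1) and (Π3).

The deterministic set $\Sigma_i=\{\rho_i^\varepsilon\le4C_3C_4m_0\}$ contains the support of $\chi_i$. On $\Sigma_i$ we claim
$$\varepsilon|\nabla z_i|+\varepsilon|G_i|+\varepsilon^2|s_i|\le Cm_0,\qquad\mathbf E\,\frac{|\nabla z_i|^2+|G_i|^2}{z_i}\le C\frac{m_0}{\varepsilon^2}+C\frac{|\bar\jmath_i|^2}{\rho_i^\varepsilon}.\tag{5.8}$$
For $G_i$ and $s_i$, use $|\partial_tU_i|\le C\rho_i^\varepsilon/\varepsilon$, the bound $\varepsilon\overline{|j_i|}\le\rho_i^\varepsilon+m_0$, and $s_i=\partial_t\bar\rho_i+\operatorname{div}\bar\jmath_i$.

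For the gradient, (5.7) gives $\varepsilon|\nabla z_i|\le C(\rho_i^\varepsilon+m\mathbf 1_{E_i})$. Here $E_i$ is the event that one of $u_i$, $u_i+b$, $u_i+\vartheta_i$ lies on a ramp. Given $\omega$, the variable $u_i$ has a bounded density on an interval of bounded length, through its dependence on $\lambda$. The relevant ramps have total length at most $C\rho_i^\varepsilon/m_0$. Hence $\mathbf P(E_i)\le C\rho_i^\varepsilon/m_0$, which proves (5.8).

The bounds (5.8) also hold everywhere for $i=0$, without the last term.

**Step 4. The new path and its diffusive cost.** Let $\tau=\varepsilon^P$, with $P>3$ a large constant. Let $\langle\cdot\rangle$ denote averaging over $y\in[0,\tau]^{n+1}$ with a fixed smooth density rescaled to this cube. Put $\xi_\tau(z)=\langle\xi(z+y)\rangle$ and
$$c=\tau+\langle\Pi(z+y)\rangle,\qquad F=\langle D\Pi(z+y)\rangle G.$$
Since $\Pi=z'+\Gamma\xi$, the ordinary chain rule gives
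$$\partial_tc+\operatorname{div}F=\Gamma\bar q+\Gamma\upsilon,\qquad\upsilon=D\xi_\tau(z)s+D^2\xi_\tau(z)[\nabla z,G].$$
Thus the error can be realized by reactions. Define $w$ by adding $(\upsilon_r)_+$ to $\bar q_r$ and $(\upsilon_r)_-$ to $\bar q_{\bar r}$, for each association $r$. Then $(c,F,w)$ is tame. Moreover $c$, $1/c$ and $w$ are bounded by $\varepsilon^{-C}$, and
$$|c-\rho^\varepsilon|\le Cm_0,\qquad|c|\le C|\rho^\varepsilon|.\tag{5.9}$$

Fix a point $(t,x)$, the variable $\lambda$, a shift $y$, and a form $\ell\in\mathscr L$ involving only small indices. Let $N_\ell$ be the event that (5.6) fails at $z+y$. Then
$$\mathbf P\big(N_\ell,\ |\ell(z+y)|\le\delta\ \big|\ \lambda\big)\le C\delta/m\qquad\text{for all }\delta>0.\tag{5.10}$$
Indeed, on $N_\ell$ some species $i\in\operatorname{supp}\ell$ is on a ramp. Fix the other phases. The values of $\omega_i$ that put $i$ on a ramp form a bounded number of intervals. On each of them $\ell(z+y)$ is monotone, with slope at least $cm$ in absolute value. This proves (5.10).

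Only small indices enter $\upsilon$. We have $|D\xi_\tau|\le C$ and $|D^2\xi_\tau|\le C/\tau$. Furthermore $D^2\xi_\tau(z)=0$ unless $|\ell(z)|\le C\tau$ for one of the forms just considered. Since all $z_i\ge c\varepsilon^3\gg\tau$, that event implies $N_\ell$ with $y=0$. From (5.8) and (5.10) we obtain
$$\mathbf E|\upsilon|\le Cm_0/\varepsilon^2.\tag{5.11}$$

If $i$ is small, convexity bounds $(|\nabla c_i|^2+|F_i|^2)/c_i$ by the sum, over these forms, of
$$\Big\langle\frac{|\ell(\nabla z)|^2+|\ell(G)|^2}{|\ell(z+y)|+\tau}\Big\rangle.$$
Off $N_\ell$ we use (5.6) and the second estimate in (5.8). On $N_\ell$ the numerator is at most $Cm^2/\varepsilon^2$. By (5.10), the reciprocal of the denominator, restricted to $N_\ell$, has conditional expectation at most $C|\log\varepsilon|/m$. Therefore
$$\mathbf E\big[\mathbf 1_{i\text{ small}}\,\Phi_i(c,F)\big]\le C|\log\varepsilon|\frac{m_0}{\varepsilon^2}+C\sum_{k=1}^n\mathbf 1_{\Sigma_k}\,\overline{|j_k|^2/\rho_k}.\tag{5.12}$$

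The right side tends to zero in $L^1$. For the first term this is (5.4). For the second, $\mathbf 1_{\Sigma_k}\to0$ in measure on $\{\rho_k>0\}$, while $|j_k|^2/\rho_k$ vanishes on $\{\rho_k=0\}$.

By (5.4), (5.11) and (5.12) we can choose $(\lambda,\omega)$ for each $\varepsilon$ so that
$$|\log\varepsilon|\,\|\upsilon\|_1+\sum_i\int_{\{i\text{ small}\}}\Phi_i(c,F)\longrightarrow0.\tag{5.13}$$

Where $i$ is not small, $c_i\asymp\rho_i^\varepsilon$, and $(\nabla c_i,F_i)$ differs from $(\nabla\rho_i^\varepsilon,\bar\jmath_i)$ by $O(m_0/\varepsilon)$. For every $\delta>0$ it follows that
$$\Phi_i(c,F)\le(1+\delta)\frac{\rho_i^\varepsilon}{c_i}\,\overline{\Phi_i(\rho,j)}+C_\delta\frac{m_0}{\varepsilon^2}.$$
The ratio $\rho_i^\varepsilon/c_i$ is bounded there and tends to $1$ in measure on $\{\rho_i>0\}$. With (5.13) we conclude that
$$\limsup\int_{\Omega_T}\Phi_i(c,F)\le\int_{\Omega_T}\Phi_i(\rho,j).$$

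**Step 5. The initial entropy and the reaction cost.** By (5.1) and (5.4),
$$\sup_t\int m_0\,dx\le C\varepsilon^{-2}\|m_0\|_1\to0.$$
Then (5.9) and Lemma 2.2 give $c\to\rho$ in $C([0,T];L^1)$ and convergence of the initial entropy. By (5.13), $w\to q$ in $L^1$.

Fix a reaction and omit its index. If it is an association, then $c^\alpha\le\Pi(z)^\alpha+1$, provided $P$ was chosen large enough. By (Π1), (Π2) and the choice of $C_3$, the function $\Pi(z)^\alpha$ is at most a multiple of (5.5). Thus $c^\alpha$ is uniformly integrable, and $c^\alpha\to\rho^\alpha$ in $L^1$. For $|\alpha|\le1$ this convergence is already known.

Convexity gives
$$h(w|kc^\alpha)\le h(\bar q|kc^\alpha)+C|\log\varepsilon|\,|\upsilon|,$$
so by (5.13) it remains to treat $h(\bar q|kc^\alpha)$. For each species,
$$\log_+(1/c_i)\le C+C\log_+(1/\rho_i^\varepsilon)+C|\log\varepsilon|\,\mathbf 1_{m_0>\varepsilon}.$$
This is clear where $i$ is not small. Where $i$ is small we use $c_i\ge\tau$, noting that $\rho_i^\varepsilon\le C\varepsilon$ if $m_0\le\varepsilon$.

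Jensen's inequality now bounds $h(\bar q|kc^\alpha)$ by a constant times
$$c^\alpha+\bar q+\bar q\log_+(1/\bar q)+\overline{q\log_+q}+\sum_{i:\alpha_i>0}\overline{q\log_+(q/\rho_i)}+|\log\varepsilon|\,\bar q\,\mathbf 1_{m_0>\varepsilon}.$$
The last term tends to zero in $L^1$ by (5.3), because $\{m_0>\varepsilon\}$ has measure $o(\varepsilon)$. The other terms converge in $L^1$, by Lemma 2.2 and the convergence of $c^\alpha$. Their limit vanishes on $\{\rho^\alpha=0\}$, where $q=0$. On $\{\rho^\alpha>0\}$ we have $h(\bar q|kc^\alpha)\to h(q|k\rho^\alpha)$ in measure.

Generalized dominated convergence yields
$$\limsup\int_{\Omega_T}h(w|kc^\alpha)\le\int_{\Omega_T}h(q|k\rho^\alpha).$$
This completes the proof of Theorem 4.3. ∎
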